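\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}

\title{Heat kernel bounds and slow modes for the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the relative motion of Lagrangian particles in the incompressible Kraichnan model of turbulent advection. Bernard, Gaw\k{e}dzki and Kupiainen asked for bounds on its transition density and predicted a short-distance expansion of this density in a discrete family of conserved zero modes and their descendants, the slow modes. For any number of particles, any dimension $d\geq2$ and any roughness exponent $\xi\in(0,2)$, we prove two-sided Gaussian bounds, uniformly in the molecular diffusivity and the infrared cutoff, and we establish the expansion, with logarithmic factors permitted. We also determine the order of growth of the number of zero modes in every symmetry sector. The proof describes intrinsic balls through the separations of pairs of particles, using a Fourier lower bound for the cometric. The modes then arise from the spectrum of a compact rescaled semigroup, and they are counted by means of Lidskii's trace theorem.
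\end{abstract}

\maketitle

\section{Introduction}

\noindent
The Kraichnan model~\cite{Kr} describes a passive scalar carried by a Gaussian velocity field that is white in time and rough in space. It is a basic model for intermittency in turbulence, see~\cite{FGV} for a survey and~\cite{LJR} for the construction of the flow. The $n$-point correlation function of the scalar is governed by the generator of the motion of $n$ particles, which is a second-order operator that degenerates whenever two particles meet. The accepted explanation of intermittency in this model~\cite{CFKL,GK} rests on the homogeneous functions annihilated by this operator. They are called zero modes, or statistical conservation laws.

Bernard, Gaw\k{e}dzki and Kupiainen~\cite{BGK} formulated the picture behind this explanation. They posed as an open problem the heat kernel and Green function bounds suggested by semiclassical analysis~\cite[footnote~3]{BGK}. They further argued that the degrees of the zero modes are discrete, that each zero mode carries an infinite tower of slow modes, and that these modes give the short-distance expansion of the heat kernel. For two particles, this can be checked by separating variables. For more particles, Eyink and Xin~\cite{EX} studied $L^2$ solutions under an eigenvalue bound for the symbol which they verified for $n\leq4$. The closest earlier work is by Hakulinen~\cite{Hak}, who obtained a local product description of the symbol, a local Harnack inequality and upper bounds for the heat kernel and the Green function, and thereby constructed the stationary correlation functions. Recent rigorous results concern dissipation and regularity of the scalar~\cite{DGP,GGM,Wsp}, and anomalous scaling in time-independent flows with a small Hurst exponent~\cite{AZ}. To our knowledge, matching heat kernel bounds and the slow mode expansion have remained unproved for $n\geq3$.

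In this paper we establish both, with no smallness assumption, and we count the zero modes. The geometric input is that the intrinsic distance between two configurations is comparable to the largest of the corresponding two-particle distances.

Fix $n\geq2$, $d\geq2$ and $\xi\in(0,2)$, and set $\alpha=\xi/2$, $\gamma=2-\xi$ and $m=(n-1)d$. We represent configurations modulo translations by the $m$-dimensional Euclidean space
\[
 X=\{x=(x_1,\dots,x_n)\in(\R^d)^n: x_1+\dots+x_n=0\}.
\]
We write $x_{ij}=x_i-x_j$ and $\sep(x)=\min_{i<j}|x_{ij}|$, and we call $Z=\{\sep=0\}$ the collision set. Given a diffusivity $\kappa\geq0$ and an infrared cutoff $\mu\geq0$, the Kraichnan cometric is, for $x,p\in X$,
\begin{equation}\label{eq:symbol}
 a(x;p)=\kappa|p|^2+\int_{\R^d}\Big|\Pi(k)\sum_{j=1}^n p_j\e^{\im\langle k,x_j\rangle}\Big|^2\frac{\dd k}{(|k|^2+\mu^2)^{(d+\xi)/2}},
\end{equation}
where $\Pi(k)$ is the orthogonal projection onto $k^\perp$. Let $M=-\operatorname{div}(a\nabla)$ be the operator on $L^2(X)$ associated with the closure $(\cE,\cF)$ of the form $\int a(x;\nabla f)\dd x$ on $C_c^\infty(X)$. The relative motion of $n$ particles has the transition semigroup $P_t=\e^{-tM}$. Its intrinsic distance is
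\[
 \rho(x,y)=\sup\{f(x)-f(y): f\in\cF_{\rm loc}\cap C(X),\ a(\cdot\,;\nabla f)\leq1\text{ a.e.}\},
\]
and $V(x,r)$ denotes the Lebesgue measure of the open $\rho$-ball $B(x,r)$. With $1/0=\infty$, put
\[
 w(r)=\big(\kappa+\min(r,1/\mu)^\xi\big)^{1/2},
\]
and let $\ell(r)$ be the positive solution of $\ell=rw(\ell)$. We write $A\asymp B$ if $cB\leq A\leq CB$ for positive constants $c$ and $C$.

\begin{thm}\label{thm:heat}
The semigroup $P_t$ has a continuous kernel which satisfies, for all $t>0$ and $x,y\in X$,
\begin{equation}\label{eq:gauss}
 \frac{c}{V(x,\sqrt t)}\exp\Big(-\frac{C\rho(x,y)^2}{t}\Big)\leq p_t(x,y)\leq\frac{C}{V(x,\sqrt t)}\exp\Big(-\frac{c\rho(x,y)^2}{t}\Big),
\end{equation}
and the scale-invariant parabolic Harnack inequality holds on all $\rho$-balls. Moreover,
\begin{equation}\label{eq:geometry}
 \rho(x,y)\asymp\max_{i<j}\frac{|x_{ij}-y_{ij}|}{w(|x_{ij}|+|y_{ij}|)},\qquad
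 V(x,r)\asymp r^m\prod_{(i,j)\in\tau}w\big(|x_{ij}|+\ell(r)\big)^d,
\end{equation}
where $0/0=0$ and $\tau$ is any Euclidean minimal spanning tree of $x_1,\dots,x_n$. All constants depend only on $n$, $d$ and $\xi$.
\end{thm}

For $m\geq3$, integration in time shows that the Green function is comparable to $\rho(x,y)^2/V(x,\rho(x,y))$.

The remaining results concern the scale-invariant case $\kappa=\mu=0$. Up to a positive factor, $M$ is then the operator
\[
 \sum_{i<j}|x_{ij}|^\xi\Big((d-1+\xi)I_d-\xi\frac{x_{ij}\otimes x_{ij}}{|x_{ij}|^2}\Big):\nabla_{x_i}\nabla_{x_j}
\]
of~\cite{BGK,Hak}. We say that a continuous function $\phi\colon X\to\mathbb C$ has \emph{degree} $\sigma\in\mathbb C$ if there are finitely many functions $\phi^{(j)}$ such that, for all $\lambda>0$ and $x\in X$,
\[
 \phi(\lambda x)=\lambda^\sigma\sum_j(\log\lambda)^j\phi^{(j)}(x).
\]
Such a function has polynomial growth. It is a \emph{zero mode} if $P_t\phi=\phi$ for all $t\geq0$, and a \emph{slow mode} if $P_t\phi$ is a polynomial in $t\geq 0$. We denote the spaces of zero modes and slow modes of degree $\sigma$ by $\cZ_\sigma\subset\cS_\sigma$.

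\begin{thm}\label{thm:modes}
Suppose that $\kappa=\mu=0$, and let $\Lambda\geq0$.
\begin{enumerate}[\rm(a)]
\item The space $\bigoplus_{\re\sigma\leq\Lambda}\cS_\sigma$ is finite-dimensional. A slow mode with $\re\sigma\leq0$ is constant.
\item The operator $M$, applied in the weak sense, maps $\cS_{\sigma+\gamma}$ onto $\cS_\sigma$ with kernel $\cZ_{\sigma+\gamma}$.
\item Let $\phi_1,\dots,\phi_J$ be a basis of the space in {\rm(a)}. There exist $\delta,c,C>0$ and continuous functions $\psi_j$ such that, for $t>0$, $|x|^\gamma\leq t$ and $y\in X$,
\[
 \Big|p_t(x,y)-\sum_{j=1}^J\phi_j(x)\psi_j(t,y)\Big|\leq\frac{C}{t^{m/\gamma}}\Big(\frac{|x|}{t^{1/\gamma}}\Big)^{\Lambda+\delta}\e^{-c|y|^\gamma/t}.
\]
For each $t$, the functions $\psi_j(t,\cdot)$ are linearly independent.
\item Let $\phi$ be a weak solution of $M\phi=0$ on $X\setminus\{0\}$ with $|\phi(x)|\leq C(|x|^{-\beta}+|x|^\Lambda)$, where $0\leq\beta<m-\gamma$. Then $\phi$ is a finite sum of zero modes.
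\end{enumerate}
\end{thm}

Parts (a) and (b) say that the slow modes have a basis of towers $\phi_{i,0},\phi_{i,1},\dots$, where $\phi_{i,0}$ is a zero mode of some degree $\sigma_i$, the function $\phi_{i,k}$ has degree $\sigma_i+k\gamma$, and $M\phi_{i,k}=\phi_{i,k-1}$. By (c), all of them occur in the expansion. Since weak solutions are locally bounded, (d) excludes non-zero homogeneous weak solutions on $X\setminus\{0\}$ with $\gamma-m<\re\sigma<0$, as expected in~\cite[Section~4]{BGK}. We do not decide whether logarithmic factors or non-real degrees actually occur, and we do not compute the degrees.

One consequence is the short-distance expansion of the stationary correlation functions anticipated in~\cite[Section~5]{KM}. A function has an \emph{expansion with degrees in} $\Gamma\subset\mathbb C$ if, for every $\Lambda$, it agrees up to $O(|x|^\Lambda)$ near zero with a finite sum of functions whose degrees lie in $\Gamma$. For a forcing covariance $\mathcal C\in C_c^\infty(\R^d)$, the stationary Hopf equations are $\Theta_0=1$ and, for even $n$ and all $t>0$,
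\begin{equation}\label{eq:hopf}
 \Theta_n=P_t\Theta_n+\int_0^tP_sF_n\dd s,\qquad F_n(x)=\sum_{i<j}\mathcal C(x_{ij})\,\Theta_{n-2}\big((x_k)_{k\neq i,j}\big).
\end{equation}
Here functions on $X$ are regarded as translation-invariant functions of the particles. The correlation functions constructed in~\cite{Hak} are bounded solutions.

\begin{cor}\label{cor:hopf}
Suppose that $\kappa=\mu=0$. There are sets $\Gamma_n\subset\mathbb C$, independent of $\mathcal C$ and finite in every half-plane $\re\sigma\leq\Lambda$, such that, for any sequence of bounded measurable solutions of~\eqref{eq:hopf}, each $\Theta_n$ has an expansion with degrees in $\Gamma_n$.
\end{cor}

The degrees are eigenvalues of a non-self-adjoint problem, so discreteness alone does not produce any zero mode involving all $n$ particles. Our last result provides them. Zero modes are usually classified by their behavior under $G=O(d)\times S_n$, see for instance~\cite{ALPP}. For an irreducible unitary representation $\pi$ of $G$ with character $\chi_\pi$, the projection onto the sector $\pi$ is
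\[
 Q_\pi f(x)=\dim\pi\int_G\overline{\chi_\pi(g)}f(g^{-1}x)\dd g,
\]
where Haar measures have mass one. The sector is \emph{non-empty} if $Q_\pi f\neq0$ for some $f\in C(X)$. For $n\geq3$, a zero mode is \emph{reducible} if it is a sum of $(n-1)$-particle zero modes, each evaluated at $n-1$ of the particles. Let $N=\sum_{j=1}^{n-1}\min(j,d)$, which is the dimension of $X/O(d)$.

\begin{thm}\label{thm:count}
Suppose that $\kappa=\mu=0$, and let $\pi$ be a non-empty sector. For all sufficiently large $\Lambda$,
\[
 \sum_{\re\sigma\leq\Lambda}\dim\cZ_\sigma\asymp\Lambda^{m-1},\qquad
 \sum_{\re\sigma\leq\Lambda}\dim Q_\pi\cZ_\sigma\asymp\Lambda^{N-1}.
\]
For $n\geq3$, both estimates remain true modulo reducible zero modes. In particular, every non-empty sector contains irreducible zero modes of infinitely many degrees.
\end{thm}

The order $\Lambda^{m-1}$ is the same as for harmonic polynomials on $\R^m$. Finite-dimensionality for harmonic functions of polynomial growth under volume doubling and a Poincar\'e inequality goes back to Colding and Minicozzi~\cite{CM}, and upper bounds of Euclidean order for uniformly elliptic operators are in~\cite{LW}. Here ellipticity fails, and the volume of the balls centered at the origin grows with the larger exponent $2m/\gamma$.

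Theorem~\ref{thm:heat} relies on Sturm's extension to Dirichlet spaces of a theorem of Grigor'yan and Saloff-Coste, see~\cite{St} and~\cite[Section~2.3]{GSC}. The enlargement factor of the ball in its hypothesis is immaterial, see~\cite[Section~9]{HK}.

\begin{thm}[Sturm~\cite{St}]\label{thm:sturm}
Consider a strongly local regular Dirichlet form on $L^2(X)$, with energy measures $\nu_f$, whose intrinsic distance is finite, complete and induces the topology of $X$. Suppose that, for all $x$, $r$ and $f\in\cF$,
\[
 V(x,2r)\leq C_0V(x,r),\qquad\inf_{b\in\R}\int_{B(x,r)}|f-b|^2\leq C_0r^2\nu_f\big(B(x,C_0r)\big).
\]
Then the scale-invariant parabolic Harnack inequality holds, weak solutions are locally H\"older continuous, and $P_t1=1$. The heat kernel is continuous, is smooth in $t$ and satisfies~\eqref{eq:gauss}, and $t|\partial_tp_t(x,y)|$ obeys the upper bound in~\eqref{eq:gauss}. The constants depend only on $C_0$.
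\end{thm}

\medskip
\paragraph{\bf Paper outline.}
Section~\ref{sec:cometric} compares the metric dual to $a$ with two-particle metrics. In Section~\ref{sec:balls}, we approximate intrinsic balls by convex sets, verify the hypotheses of Theorem~\ref{thm:sturm} and obtain Theorem~\ref{thm:heat}. Section~\ref{sec:spectral} identifies the slow modes with the generalized eigenfunctions of a compact semigroup, whose traces are estimated in Section~\ref{sec:traces}. Theorem~\ref{thm:modes}, Corollary~\ref{cor:hopf} and Theorem~\ref{thm:count} are proved in Section~\ref{sec:proofs}.

\section{The Kraichnan cometric and its Dirichlet form}\label{sec:cometric}

\noindent
We estimate the cometric from above on covectors involving two particles, and from below through its Fourier representation. Habermann and Sommer~\cite{HS} combine these two kinds of estimates to control geodesic balls in landmark spaces, using the bound for the smallest eigenvalue of a kernel matrix in~\cite[Chapter~12]{Wen}. We need a bound that is sharp in every direction, and we obtain it by testing against one divergence-free field for each edge of a spanning tree. For $\kappa=\mu=0$, the outcome is a global form of the local description in~\cite{Hak}. In this section and the next, constants depend only on $n$, $d$ and $\xi$.

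The function $w$ is non-decreasing and satisfies
\begin{equation}\label{eq:w}
 w(\lambda r)\leq\lambda^\alpha w(r)\quad\text{for }\lambda\geq1.
\end{equation}
As $\alpha<1$, it follows that $r\mapsto\ell(r)$ is an increasing bijection of $(0,\infty)$ with $\ell(2r)\leq2^{2/\gamma}\ell(r)$.

Let $\tau$ be a minimal spanning tree for $x\in X$, with arbitrarily oriented edges. For $e=(i,j)\in\tau$ and $v,p\in X$, write $v_e=v_{ij}$, let $S_e$ be the component of $\tau\setminus e$ containing $i$, and set $p^e=\sum_{k\in S_e}p_k$. Summation by parts on the tree gives
\begin{equation}\label{eq:parts}
 \langle p,v\rangle=\sum_{e\in\tau}\langle p^e,v_e\rangle.
\end{equation}
Since exchanging an edge cannot shorten $\tau$, we have
\begin{equation}\label{eq:tree}
 |x_e|\leq|x_{ij}|\quad\text{whenever $e$ lies on the path in $\tau$ from $i$ to $j$.}
\end{equation}

\begin{lemma}\label{lem:metric}
For $x\notin Z$, the form $a(x;\cdot)$ is positive-definite, and its dual norm satisfies
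\[
 |v|_x:=\sup_{p\neq0}\frac{\langle p,v\rangle}{\sqrt{a(x;p)}}\asymp\max_{i<j}\frac{|v_{ij}|}{w(|x_{ij}|)}.
\]
\end{lemma}
\begin{proof}
We first show that, for every $e\in\tau$,
\begin{equation}\label{eq:edge}
 w(|x_e|)\,|p^e|\leq C\sqrt{a(x;p)}.
\end{equation}
Set $\delta=\min(|x_e|,1/\mu)$ and fix a unit vector $b\in\R^d$. Let $\Omega\subset\R^d$ be the union of the open balls of radius $\delta/2$ around the points $x_j$ with $j\in S_e$. By~\eqref{eq:tree}, it contains no other particle. Choose $\eta\in C_c^\infty(\Omega)$ equal to one near these points, with $|\nabla^l\eta|\leq C_l\delta^{-l}$. In each component of $\Omega$, pick a point $z_0$ and define on that component
\[
 \Psi(z)=\frac{b\otimes(z-z_0)-(z-z_0)\otimes b}{d-1}.
\]
This matrix field is antisymmetric with row-wise divergence $b$, and $|\Psi|\leq C\delta$ because the components have diameter at most $n\delta$. Hence $u=\operatorname{div}(\eta\Psi)$ is divergence-free, equals $b$ at $x_j$ for $j\in S_e$, and vanishes at the other particles. It also satisfies $\|\nabla^lu\|_{L^1}\leq C_l\delta^{d-l}$, so that $|\widehat u(k)|\leq C_l\delta^d(1+\delta|k|)^{-l}$. Using Fourier inversion, the relation $\widehat u=\Pi\widehat u$, the Cauchy--Schwarz inequality and $\mu\leq1/\delta$, we get
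\[
 \langle b,p^e\rangle^2=\Big(\sum_j\langle p_j,u(x_j)\rangle\Big)^2
 \leq Ca(x;p)\int|\widehat u(k)|^2(|k|^2+\mu^2)^{\frac{d+\xi}2}\dd k\leq C\delta^{-\xi}a(x;p).
\]
Together with $\kappa|p^e|^2\leq n\,a(x;p)$, this proves~\eqref{eq:edge}. Positive-definiteness and the upper bound for $|v|_x$ now follow from~\eqref{eq:parts}.

For the lower bound, take $p_i=b$, $p_j=-b$ and all other components zero. Then $\langle p,v\rangle=\langle b,v_{ij}\rangle$, while
\[
 a(x;p)\leq2\kappa+\int\frac{\min(4,|k|^2|x_{ij}|^2)}{(|k|^2+\mu^2)^{(d+\xi)/2}}\dd k\leq Cw(|x_{ij}|)^2.\qedhere
\]
\end{proof}

Thus $a$ is continuous on $X$ and locally uniformly elliptic outside the closed null set $Z$. If a sequence in $C_c^\infty(X)$ tends to zero in $L^2$ and is Cauchy in energy, its gradients tend to zero in $L^2_{\rm loc}(X\setminus Z)$, and so its energy tends to zero. The form is therefore closable. Its closure is a strongly local regular Dirichlet form with energy measures $a(x;\nabla f)\dd x$, where $\nabla f$ is the weak gradient on $X\setminus Z$, and $\cF_{\rm loc}$ contains all locally Lipschitz functions. As $Z$ is a finite union of subspaces of codimension $d\geq2$, it has zero $H^1$-capacity. Hence $C_c^\infty(X\setminus Z)$ is a form core, and $M$ is the Friedrichs extension used in~\cite{BGK}.

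\section{Pairwise separations on intrinsic balls}\label{sec:balls}

\noindent
We show that intrinsic balls are comparable to convex sets in which most straight segments move away from the collision set at a linear rate. Integrating along these segments gives both the distance estimate and the Poincar\'e inequality. Arguments with families of curves adapted to a degenerate operator go back to Franchi and Lanconelli~\cite{FL}.

Fix $x\in X$ and $r>0$, write $\ell=\ell(r)$, and define
\[
 \|v\|=\max_{i<j}\frac{|v_{ij}|}{w(|x_{ij}|+\ell)},\qquad K=K(x,r)=\{y\in X:\|y-x\|<r\}.
\]
By~\eqref{eq:w} and Bernoulli's inequality,
\begin{equation}\label{eq:radius}
 \ell\leq rw(|x_{ij}|+\ell)\leq\ell\,(1+|x_{ij}|/\ell)^\alpha\leq\ell+\alpha|x_{ij}|.
\end{equation}

\begin{lemma}\label{lem:box}
We have $|K|\asymp r^m\prod_{e\in\tau}w(|x_e|+\ell)^d$ and, for $y\in K\setminus Z$ and $v\in X$,
\[
 c\|v\|\leq|v|_y\leq C\Big(1+\frac{\ell}{\sep(y)}\Big)^\alpha\|v\|.
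\]
\end{lemma}
\begin{proof}
By~\eqref{eq:tree}, restricting the maximum in $\|v\|$ to the edges of $\tau$ changes it by at most a factor $n$. The vectors $v_e$ are linear coordinates on $X$, and there are finitely many trees, so the volume estimate follows.

For $y\in K$, the bound~\eqref{eq:radius} gives $|y_{ij}-x_{ij}|\leq\ell+\alpha|x_{ij}|$, and therefore $|y_{ij}|+\ell\asymp|x_{ij}|+\ell$. By~\eqref{eq:w},
\[
 cw(|y_{ij}|)\leq w(|x_{ij}|+\ell)\leq C(1+\ell/|y_{ij}|)^\alpha w(|y_{ij}|).
\]
It remains to apply Lemma~\ref{lem:metric} at $y$.
\end{proof}

\begin{lemma}\label{lem:segments}
Let $c_1=1/(2mn^2)$. For every $y\in K$, the set
\[
 K_y=\{z\in K:\sep((1-s)y+sz)\geq c_1s\ell\text{ for all }s\in[0,1]\}
\]
has measure at least $\frac34|K|$. For $z\in K_y$ and $s\in(0,1]$, we have
\begin{equation}\label{eq:speed}
 |z-y|_{(1-s)y+sz}\leq Crs^{-\alpha}.
\end{equation}
\end{lemma}
\begin{proof}
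Fix $i<j$. Since $d\geq2$, there is a unit vector $b$ orthogonal to $y_{ij}$, and then
\[
 |(1-s)y_{ij}+sz_{ij}|\geq s|\langle b,z_{ij}\rangle|.
\]
Moving the $i$th particle of $x$ by less than $\ell$ and recentering gives a point of $K$, by~\eqref{eq:radius}. So $z\mapsto\langle b,z_{ij}\rangle$ maps $K$ onto an interval of length at least $2\ell$. The closure of $K$ contains the cones over any level section whose apexes are a maximizer and a minimizer of this functional. Hence the law of the functional under the uniform distribution on $K$ has density at most $m/(2\ell)$. It follows that $|\langle b,z_{ij}\rangle|<c_1\ell$ on at most a fraction $mc_1$ of $K$. Summing over pairs proves the first claim, and~\eqref{eq:speed} follows from Lemma~\ref{lem:box}.
\end{proof}

The next lemma uses that $s^{-\alpha}$ is integrable at zero, that is, that $\xi<2$.

\begin{lemma}\label{lem:poincare}
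We have $B(x,cr)\subset K\subset B(x,Cr)$. Moreover, for $f\in\cF$ with mean $f_K$ on $K$,
\[
 \int_K|f-f_K|^2\leq Cr^2\int_Ka(y;\nabla f)\dd y.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:box}, the function $y\mapsto c\min(\|y-x\|,r)$ is admissible in the definition of $\rho$. This gives the first inclusion. Conversely, mollification shows that the increment of an admissible function along a compact segment in $X\setminus Z$ is at most the length of the segment in the norms $|\cdot|_y$. By continuity and~\eqref{eq:speed}, we get $\rho(y,z)\leq Cr$ for all $y\in K$ and $z\in K_y$. Since $K_x\cap K_y\neq\emptyset$, the second inclusion follows.

For the last claim, we may assume that $f\in C_c^\infty(X)$. Set $h=\sqrt{a(\cdot\,;\nabla f)}$. For $z\in K_y$,
\[
 |f(y)-f(z)|\leq Cr\int_0^1s^{-\alpha}h((1-s)y+sz)\dd s.
\]
Changing variables in $y$ if $s\leq1/2$, and in $z$ otherwise, we see that $h((1-s)y+sz)^2$ has integral at most $2^m|K|\int_Kh^2$ over $K\times K$. Minkowski's inequality yields
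\[
 \int_KI(y)\dd y\leq Cr^2|K|\int_Kh^2,\qquad\text{where }I(y)=\int_{K_y}|f(y)-f(z)|^2\dd z.
\]
As $|K_y\cap K_{y'}|\geq|K|/2$, we have $|f(y)-f(y')|^2\leq4(I(y)+I(y'))/|K|$. Integrating over $y,y'\in K$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
The sets $K(x,r)$ are bounded open neighborhoods of $x$ which shrink to $x$ as $r\to0$ and exhaust $X$ as $r\to\infty$. By Lemma~\ref{lem:poincare}, the distance $\rho$ is finite, induces the Euclidean topology and has compact closed balls. Lemmas~\ref{lem:box} and~\ref{lem:poincare}, together with~\eqref{eq:w}, give the formula for $V$, volume doubling and the Poincar\'e inequality. Thus Theorem~\ref{thm:sturm} applies.

To obtain the formula for $\rho$, define $r_{ij}\geq0$ by $r_{ij}w(|x_{ij}|+\ell(r_{ij}))=|x_{ij}-y_{ij}|$, with $\ell(0)=0$. Then $y\in K(x,r)$ exactly when $r>\max r_{ij}$, so that $\rho(x,y)\asymp\max r_{ij}$. By~\eqref{eq:radius},
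\[
 |x_{ij}|+\ell(r_{ij})\asymp|x_{ij}|+|x_{ij}-y_{ij}|\asymp|x_{ij}|+|y_{ij}|,
\]
and the formula follows from~\eqref{eq:w}.
\end{proof}

\section{Spectral decomposition for the rescaled semigroup}\label{sec:spectral}

\noindent
From now on, $\kappa=\mu=0$ and functions are complex-valued. We compose the heat semigroup with a dilation and show that the result is compact on a weighted space. Slow modes are already interpreted as resonances in~\cite{BGK}, and similarity variables on weighted spaces are a standard tool for parabolic equations, see for instance~\cite{GW}.

Let $D_\lambda f(x)=f(\lambda x)$ and $R(x)=\rho(0,x)\asymp|x|^{\gamma/2}$. Since $a(\lambda x;p)=\lambda^\xi a(x;p)$, we have $R(\lambda x)^2=\lambda^\gamma R(x)^2$ and
\begin{equation}\label{eq:scaling}
 MD_\lambda=\lambda^\gamma D_\lambda M,\quad P_tD_\lambda=D_\lambda P_{\lambda^\gamma t},\quad p_t(x,y)=\lambda^mp_{\lambda^\gamma t}(\lambda x,\lambda y).
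\end{equation}
For $\lambda\in(0,1]$, define $T_\lambda=D_\lambda P_{1-\lambda^\gamma}$, and set $T=T_{1/2}$ and $U=MT$. On $L^2(X)$, the relations~\eqref{eq:scaling} give
\begin{equation}\label{eq:algebra}
 T_\lambda T_\theta=T_{\lambda\theta},\qquad D_\lambda P_1=P_1T_\lambda,\qquad UT_\lambda=\lambda^\gamma T_\lambda U.
\end{equation}
By Theorem~\ref{thm:sturm}, we can fix $\eps>0$ such that
\begin{equation}\label{eq:upper}
 p_t(x,y)+t|\partial_tp_t(x,y)|\leq\frac{C}{V(x,\sqrt t)}\e^{-8\eps\rho(x,y)^2/t}.
\end{equation}
We will often use that $V(x,\sqrt t)\geq ct^{m/\gamma}$ by~\eqref{eq:geometry}, and that $\int\e^{-c\rho(x,y)^2/t}\dd y\leq CV(x,\sqrt t)$ by doubling. Set
\[
 H=L^2\big(X,\e^{-2\eps R(x)^2}\dd x\big),
\]
which contains $L^2(X)$ as a dense subspace. By~\eqref{eq:upper}, the inequality $R(y)^2\leq2R(x)^2+2\rho(x,y)^2$ and the Cauchy--Schwarz inequality, the operators $P_t$ and $\partial_tP_t$ map $H$ continuously to $C(X)$, with the topology of locally uniform convergence. The bounds are locally uniform in $t\in(0,2]$, and $P_tf(x)$ is jointly continuous in $(t,x)$.

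\begin{lemma}\label{lem:compact}
The operators $U$ and $T_\lambda$, for $\lambda<1$, are Hilbert--Schmidt on $H$, and~\eqref{eq:algebra} holds on $H$. With $t=1-\lambda^\gamma$, there is a constant $b\geq1$ such that
\begin{equation}\label{eq:kernel}
 k_\lambda(x,y):=\e^{-\eps R(x)^2}p_t(\lambda x,y)\e^{\eps R(y)^2}\leq C\e^{-\eps tR(x)^2/2}p_{bt}(\lambda x,y).
\end{equation}
\end{lemma}
\begin{proof}
From $R(y)\leq R(\lambda x)+\rho(\lambda x,y)$ and $R(\lambda x)^2=(1-t)R(x)^2$, we get
\[
 R(y)^2\leq\frac{R(\lambda x)^2}{1-t/2}+\frac{\rho(\lambda x,y)^2}{t/2}\leq\Big(1-\frac t2\Big)R(x)^2+\frac{2\rho(\lambda x,y)^2}t.
\]
Now~\eqref{eq:kernel} follows from~\eqref{eq:upper}, the lower bound in~\eqref{eq:gauss} and doubling. The isometry $f\mapsto\e^{-\eps R^2}f$ from $H$ to $L^2(X)$ turns $T_\lambda$ into the operator with kernel $k_\lambda$, and
\[
 \int k_\lambda(x,y)^2\dd y\leq C\e^{-\eps tR(x)^2}p_{2bt}(\lambda x,\lambda x)\leq Ct^{-m/\gamma}\e^{-\eps tR(x)^2}.
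\]
This is integrable in $x$. The same argument applies to $U=-2^{-\gamma}D_{1/2}\partial_tP_t$ with $t=1-2^{-\gamma}$. The identities~\eqref{eq:algebra} extend by density.
\end{proof}

Let $H_\sigma$ be the space of $f\in H$ for which $\lambda^{-\sigma}T_\lambda f$ is a polynomial in $\log\lambda$ on $(0,1]$. For $\Lambda\in\R$, set
\[
 H_{\leq\Lambda}=\bigoplus_{\re\sigma\leq\Lambda}H_\sigma,\qquad H_{>\Lambda}=\{f\in H:\|T_\lambda f\|_H=o(\lambda^\Lambda)\text{ as }\lambda\to0\}.
\]
We recall that a non-zero finite combination of the functions $\lambda^\sigma(\log\lambda)^j$ with $\re\sigma\leq\Lambda$ is never $o(\lambda^\Lambda)$ as $\lambda\to0$.

\begin{lemma}\label{lem:splitting}
The space $H_{\leq\Lambda}$ is finite-dimensional and consists of continuous functions, the space $H_{>\Lambda}$ is closed, and $H=H_{\leq\Lambda}\oplus H_{>\Lambda}$. Both summands are invariant under all $T_\lambda$. There is $\delta>0$ such that $T_\lambda$ has norm at most $C\lambda^{\Lambda+\delta}$ on $H_{>\Lambda}$ for $\lambda\leq1/2$.
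\end{lemma}
\begin{proof}
Let $H=H'\oplus H''$ be the Riesz decomposition for the compact operator $T$, where the finite-dimensional space $H'$ belongs to the eigenvalues of modulus at least $2^{-\Lambda}$. Both spaces are invariant under all $T_\lambda$. On $H''$, the spectral radius of $T$ is less than $2^{-\Lambda}$. As $\|T_\lambda\|$ is bounded for $\lambda\in[1/4,1/2]$, the stated decay holds on $H''$.

Each $f\in H'$ has the form $Th$. Hence $f$ is continuous, and $T_\lambda f(x)=T_{\lambda/2}h(x)$ is continuous in $\lambda\in(0,1]$. The restriction of the semigroup to $H'$ is therefore $\lambda^A$ for a matrix $A$, whose eigenvalues have real part at most $\Lambda$. This shows that $H'\subset H_{\leq\Lambda}$ and $H''\subset H_{>\Lambda}$. Since $H_{\leq\Lambda}\cap H_{>\Lambda}=\{0\}$, both inclusions are equalities.
\end{proof}

The operator $T$ is invertible on the algebraic direct sum $\cH=\bigoplus_\sigma H_\sigma$, so we can define $L=UT^{-1}$ on $\cH$.

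\begin{lemma}\label{lem:towers}
For every $\sigma$, we have $LH_{\sigma+\gamma}=H_\sigma$, and $P_1$ maps $H_\sigma$ bijectively onto $\cS_\sigma$. Each $f\in\cH$ has polynomial growth, is annihilated by a power of $L$, and satisfies $P_tf=\e^{-tL}f$ for $t\geq0$ as well as $Mf=Lf$ in the weak sense.
\end{lemma}
\begin{proof}
The last identity in~\eqref{eq:algebra} shows that $UH_{\sigma+\gamma}\subset H_\sigma$ and $UH_{>\Lambda+\gamma}\subset H_{>\Lambda}$. The operator $M$ is injective on $L^2(X)$, because $\|P_t\|_{L^2\to L^\infty}\to0$ as $t\to\infty$. So the self-adjoint operator $MP_t$ has dense range in $L^2(X)$, and consequently $U$ has dense range in $H$. Projecting onto the finite-dimensional space $H_{\leq\Lambda}$, we find $UH_{\leq\Lambda+\gamma}=H_{\leq\Lambda}$. Thus $LH_{\sigma+\gamma}=H_\sigma$. As $H_\sigma=\{0\}$ when $\re\sigma$ is sufficiently negative, each $f\in\cH$ is annihilated by a power of $L$.

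For $h\in H$ and $s\in[0,1]$, we have
\[
 P_sTh=D_{1/2}P_{1-2^{-\gamma}(1-s)}h,\qquad P_sUh=-\partial_s\big(D_{1/2}P_{1-2^{-\gamma}(1-s)}h\big),
\]
since these identities hold on $L^2(X)$ and extend by continuity. It follows that $\partial_sP_sf=-P_sLf$ pointwise for $f\in\cH$, and Taylor's formula gives $P_sf=\e^{-sL}f$ for $s\in[0,1]$. In particular, $P_1$ is a bijection of $\cH$.

By~\eqref{eq:algebra}, the dilations $D_\lambda$ with $\lambda\leq1$ act on $P_1H_\sigma$ as $\lambda^A$, where $A$ has the single eigenvalue $\sigma$. Taking inverses extends this to all $\lambda>0$, so the elements of $P_1H_\sigma$ have degree $\sigma$. Hence $\cH=P_1\cH$ consists of functions of polynomial growth, and the semigroup property gives $P_t=\e^{-tL}$ on $\cH$ for all $t\geq0$. This proves $P_1H_\sigma\subset\cS_\sigma$.

Conversely, let $\phi\in\cS_\sigma$ and extend the polynomial $u(t)=P_t\phi$ to $t\in\R$. By interpolation, its coefficients are continuous functions of polynomial growth. The identity $P_su(t)=u(t+s)$ is polynomial in $t$, so it holds for all real $t$. For $f=u(-1)$, we obtain $P_1f=\phi$ and $T_\lambda f=D_\lambda u(-\lambda^\gamma)$. Now $\lambda^{-\sigma}D_\lambda u(\lambda^\gamma t)$ is a polynomial in $t$, and for $t\geq0$ it equals $\lambda^{-\sigma}P_tD_\lambda\phi$, which is a polynomial in $\log\lambda$. Interpolating in $t$, we see that it is also a polynomial in $\log\lambda$ for $t=-1$. Thus $f\in H_\sigma$.

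Finally, write a given $f\in\cH$ as $P_1h$ with $h\in\cH$, and take $h_k\in L^2(X)$ converging to $h$ in $H$. Then $P_1h_k\to f$ and $MP_1h_k\to Lf$ locally uniformly. We apply Caccioppoli's inequality
\begin{equation}\label{eq:cacc}
 \int\eta^2a(\cdot\,;\nabla v)\leq4\int|v|^2a(\cdot\,;\nabla\eta)+2\int\eta^2|v|\,|Mv|,\qquad\eta\in C_c^\infty(X;\R),
\end{equation}
to the differences $v=P_1h_k-P_1h_l$. It shows that the convergence also holds locally in energy, so that $f\in\cF_{\rm loc}$ and $Mf=Lf$ weakly.
\end{proof}

\section{Control for traces in symmetry sectors}\label{sec:traces}

\noindent
We bound the Hilbert--Schmidt norm of $Q_\pi T_\lambda$ from above and its trace from below as $\lambda\to1$. As for equivariant heat traces on compact manifolds~\cite{BH,Don}, the main contribution comes from generic orbits. To cover both estimates in Theorem~\ref{thm:count}, we let $G$ be either $O(d)\times S_n$ or the trivial group. In the second case, $Q_\pi$ is the identity and $N$ stands for $m$. The group preserves $p_t$ and $\rho$, so $Q_\pi$ commutes with the operators of Section~\ref{sec:spectral}.

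Call a configuration \emph{regular} if its pairwise distances are non-zero and distinct and its particles span a space of dimension $\min(n-1,d)$. The other configurations form a $G$-invariant proper algebraic subset $X_{\rm s}$ of $X$. The stabilizers $G_y$ of regular configurations are mutually conjugate. For $G=O(d)\times S_n$ and $n\geq3$, this holds because $G_y$ consists of the orthogonal maps fixing the span of $y$ pointwise. For $n=2$, it holds because $O(d)$ is transitive on spheres. Define the $G$-invariant function
\[
 q_s(y)=\int_Gp_s(y,gy)\dd g.
\]

\begin{lemma}\label{lem:orbits}
Fix $c_0>0$. For sufficiently small $t>0$,
\[
 \int_X\e^{-c_0R^2}q_{t^2}\asymp t^{-N}.
\]
For every $\eta>0$, there is a compact set $Y$ of regular configurations such that the part of this integral over $X\setminus Y$ is at most $\eta t^{-N}$ for sufficiently small $t$.
\end{lemma}
\begin{proof}
For $y\in B(z,t)$, the bounds~\eqref{eq:gauss} give
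\[
 \frac c{V(z,t)}\int_G\mathbf 1_{B(z,t)}(gy)\dd g\leq q_{t^2}(y)\leq C\int_Gp_{Ct^2}(z,gy)\dd g.
\]
All three expressions are $G$-invariant in $y$, so the inequalities hold on the tube $GB(z,t)$. The left-hand side vanishes outside this tube. Integrating, we obtain, uniformly in $z$ and $t$,
\begin{equation}\label{eq:tube}
 \int_{GB(z,t)}q_{t^2}\asymp1.
\end{equation}
It remains to count tubes.

For a tree $\tau$ with ordered edges, let $X_\tau$ be the closed $O(d)$-invariant set of configurations for which $\tau$ is minimal. The map $\Phi_\tau(x)=(x_e|x_e|^{-\alpha})_{e\in\tau}$ is an $O(d)$-equivariant homeomorphism from $X$ to $(\R^d)^{n-1}$ with $|\Phi_\tau(x)|\leq CR(x)$. For $x,y\in X_\tau$, we deduce from~\eqref{eq:geometry} and~\eqref{eq:tree} that
\[
 \rho(x,y)\leq C\sum_{e\in\tau}\frac{|x_e-y_e|}{(|x_e|+|y_e|)^\alpha}\leq C|\Phi_\tau(x)-\Phi_\tau(y)|,
\]
where the last step is the mean value inequality for $z\mapsto z|z|^{\alpha/(1-\alpha)}$. Let $W\subset(\R^d)^{n-1}$ be the $N$-dimensional subspace in which the $j$th vector lies in the span of the first $\min(j,d)$ coordinate vectors. By Gram--Schmidt orthogonalization, it meets every $O(d)$-orbit. If $G$ is trivial, take $W=(\R^d)^{n-1}$ instead.

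For a compact $G$-invariant set $F$, put $A_\tau=\Phi_\tau(F\cap X_\tau)\cap W$, and let $A_\tau^t$ be its $t$-neighborhood in $W$. Choose a maximal $ct$-separated subset of each $A_\tau$, with $c$ small. The tubes of radius $t$ around the preimages of these points cover $F$. By~\eqref{eq:tube},
\begin{equation}\label{eq:cover}
 \int_Fq_{t^2}\leq Ct^{-N}\sum_\tau|A_\tau^t|.
\end{equation}
For $F=\{R\leq r\}$ and $r\geq t$, this is at most $C(r/t)^N$. Summing over shells proves the upper bound in the lemma. It also shows that $\{R>r\}$ contributes at most $\eta t^{-N}/2$ if $r$ is large.

For such an $r$, apply~\eqref{eq:cover} to the set of points of $\{R\leq r\}$ at Euclidean distance at most $\delta$ from $X_{\rm s}$. As $\delta\to0$, the compact sets $A_\tau$ decrease to a subset of $\Phi_\tau(X_{\rm s})\cap W$. This is a null set in $W$. Indeed, $\Phi_\tau^{-1}(W)$ is a linear subspace which meets every orbit, so it intersects $X_{\rm s}$ in a proper algebraic subset. Moreover, $\Phi_\tau$ is smooth except where some $x_e$ vanishes, and such points are mapped into proper subspaces of $W$. The second claim thus holds with $Y=\{R\leq r,\ \operatorname{dist}(\cdot,X_{\rm s})\geq\delta\}$ for small $\delta$.

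For the lower bound, consider the Gram map $x\mapsto(\langle x_i,x_j\rangle)_{i,j<n}$, or the identity map if $G$ is trivial. By~\eqref{eq:geometry}, it is Lipschitz with respect to $\rho$ on $\{R\leq1\}$. The image of $\{R\leq1/2\}$ contains a piece of an $N$-dimensional manifold, which in the first case consists of positive semidefinite matrices of rank $\min(n-1,d)$. We can therefore find at least $ct^{-N}$ points in $\{R\leq1/2\}$ whose images are $Ct$-separated, with $C$ large. Their tubes of radius $t$ lie in $\{R\leq1\}$. As the Gram map is $O(d)$-invariant, no point belongs to more than $n!$ of them, and~\eqref{eq:tube} gives the lower bound.
\end{proof}

\begin{lemma}\label{lem:trace}
For $\lambda<1$, the operator $Q_\pi T_\lambda$ is of trace class on $H$. For sufficiently small $t=1-\lambda^\gamma$, we have $\|Q_\pi T_\lambda\|_{\rm HS}^2\leq Ct^{-N}$. If the sector $\pi$ is non-empty, we also have $\re\tr(Q_\pi T_\lambda)\geq ct^{-N}$.
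\end{lemma}
\begin{proof}
We average~\eqref{eq:kernel} over $G$, use the semigroup property, and substitute $y=\lambda t^{1/\gamma}x$ by means of~\eqref{eq:scaling}. For $\lambda\geq1/2$, this gives
\[
 \|Q_\pi T_\lambda\|_{\rm HS}^2\leq C\int\e^{-\eps tR(x)^2}q_{2bt}(\lambda x)\dd x\leq C\int\e^{-\eps R(y)^2}q_{2bt^2}(y)\dd y,
\]
and the upper bound follows from Lemma~\ref{lem:orbits}.

The operator $Q_\pi T_\lambda=(Q_\pi T_{\sqrt\lambda})T_{\sqrt\lambda}$ is a product of two Hilbert--Schmidt operators. Its trace is the integral over the diagonal of the composition of their kernels. After the substitution $y=t^{1/\gamma}x$, this reads
\[
 \tr(Q_\pi T_\lambda)=\dim\pi\int_XI_\pi(y)\dd y,\qquad I_\pi(y)=\int_G\overline{\chi_\pi(g)}\,p_{t^2}(\lambda y,gy)\dd g.
\]
Let $I(y)$ be the same integral without the character, so that $|I_\pi|\leq(\dim\pi)I$. We have $\rho(\lambda y,y)\leq CtR(y)$ by~\eqref{eq:geometry}, and $\rho(\lambda y,gy)\geq R(y)-R(\lambda y)\geq tR(y)/2$. Consequently,
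\begin{equation}\label{eq:shift}
 \rho(\lambda y,gy)\asymp\rho(y,gy)+tR(y).
\end{equation}
By~\eqref{eq:gauss}, the symmetry of $p_{t^2}$ and $V(gy,t)=V(y,t)$, it follows that
\begin{equation}\label{eq:I}
 c\,\e^{-CR^2}q_{ct^2}\leq I\leq C\e^{-cR^2}q_{Ct^2}.
\end{equation}
In particular, $\int I\geq ct^{-N}$.

We still have to exclude cancellation caused by the character. In the definition of $I_\pi(y)$, we may replace $\overline{\chi_\pi(g)}$ by
\[
 \omega_y(g)=\int_{G_y}\overline{\chi_\pi(gh)}\dd h.
\]
For regular $y$ and $g\in G_y$, this is the dimension of the space of $G_y$-fixed vectors of $\pi$, which does not depend on $y$. If it were zero, then $\int_{G_y}\pi(h)\dd h=0$, and $Q_\pi f$ would vanish at all regular configurations for every continuous $f$. Since the sector is non-empty, the dimension is at least one.

Let $Y$ be a compact set of regular configurations. We claim that there is $\delta>0$ such that $\re\omega_y(g)\geq1/2$ whenever $y\in Y$ and $\rho(y,gy)<\delta$. If not, take counterexamples $y_k\to y$ and $g_k\to g\in G_y$, and write $G_{y_k}=h_kG_yh_k^{-1}$, where we may assume $h_k\to h$. Then $hG_yh^{-1}\subset G_y$. These compact Lie groups have the same dimension and the same number of components, so they are equal. Hence $\omega_{y_k}(g_k)\to\omega_y(g)\geq1$, which is a contradiction.

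By~\eqref{eq:shift}, the elements $g$ with $\rho(y,gy)\geq\delta$ contribute $O(t^{-2m/\gamma}\e^{-c/t^2})$ to $I$ and $I_\pi$. Thus $\re I_\pi\geq I/2-o(1)$ uniformly on $Y$, and
\[
 \re\int_XI_\pi\geq\frac12\int_XI-(1+\dim\pi)\int_{X\setminus Y}I-o(1).
\]
By~\eqref{eq:I} and Lemma~\ref{lem:orbits}, we can choose $Y$ so that the second term is at most half of the first.
\end{proof}

\section{Expansion and counting arguments}\label{sec:proofs}

\noindent
We now derive the expansions from the spectral decomposition, and the number of zero modes from the trace estimates.

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
Finite-dimensionality follows from Lemmas~\ref{lem:splitting} and~\ref{lem:towers}. If $\phi$ has degree $\sigma$ with $\re\sigma\leq0$, then $\phi(\lambda x)-\phi(0)$ is a combination of powers and logarithms of $\lambda$ with exponents of non-positive real part. It tends to zero as $\lambda\to0$, so it vanishes. This proves (a). Part (b) follows from Lemma~\ref{lem:towers}, because $L$ commutes with $P_1=\e^{-L}$, and $L\phi=0$ exactly when $P_t\phi=\phi$ for all $t$.

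For (c), let $E$ be the projection onto $H_{\leq\Lambda}$ along $H_{>\Lambda}$. By~\eqref{eq:algebra} and Lemma~\ref{lem:splitting}, for $f\in H$ and $\lambda\leq1/2$,
\begin{equation}\label{eq:expansion}
 D_\lambda P_1f-D_\lambda P_1Ef=P_1T_\lambda(f-Ef)=O\big(\lambda^{\Lambda+\delta}\|f\|_H\big)
\end{equation}
uniformly on bounded sets, and $P_1Ef$ is a combination of $\phi_1,\dots,\phi_J$. We take $f=p_1(\cdot,y)$, which depends continuously on $y$. From~\eqref{eq:upper} and $2R(z)^2\geq R(y)^2-2\rho(y,z)^2$, we get $\|f\|_H\leq C\e^{-\eps R(y)^2/2}$. This gives the expansion for $t=2$, with coefficients of the same decay in $y$. The case of general $t$ follows from~\eqref{eq:scaling}, as the span of the $\phi_j$ is invariant under dilations.

To see the linear independence, write $\phi_i=P_th_i$, where $h_i=\e^{tL}\phi_i$ has polynomial growth. Integrating the expansion against $h_i$ shows that
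\[
 \phi_i(x)-\sum_j\phi_j(x)\int\psi_j(t,y)h_i(y)\dd y=O(|x|^{\Lambda+\delta}).
\]
The left-hand side is a combination of $\phi_1,\dots,\phi_J$, so it vanishes. Hence the $h_i$ are biorthogonal to the $\psi_j(t,\cdot)$.

For (d), we may assume that $\phi$ is real. Fix $x$ and set $u_t=p_t(x,\cdot)$. For small $r$, let $\eta$ be a smooth cutoff equal to one on $\{r\leq|y|\leq1/r\}$ and supported in $\{r/2\leq|y|\leq2/r\}$, with $|\nabla\eta(y)|\leq C/|y|$. Since $\cE(\phi,\eta u_t)=0$, we have
\[
 \frac{\mathrm d}{\mathrm dt}\int\eta\phi u_t=-\cE(\eta\phi,u_t)=\int\big\langle u_t\nabla\phi-\phi\nabla u_t,\,a\nabla\eta\big\rangle.
\]
The integrand is supported on two annuli $|y|\asymp s$, where $s=r$ or $s=1/r$. By the Cauchy--Schwarz inequality and~\eqref{eq:cacc}, each contributes at most
\[
 Cs^{m-\gamma}\sup|\phi|\,\sup\big(|u_t|+s^\gamma|\partial_tu_t|\big),
\]
with suprema over a slightly larger annulus. As $r\to0$, this tends to zero locally uniformly in $t>0$. For the inner annulus we use $\beta<m-\gamma$, and for the outer one we use~\eqref{eq:upper}. So $P_t\phi$ does not depend on $t>0$. Since $P_t\phi\to\phi$ in $L^1_{\rm loc}$ as $t\to0$, the function $\phi$ has a continuous version on $X$ with $P_t\phi=\phi$ and $|\phi|\leq C(1+|x|^\Lambda)$.

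It follows that $\phi=T_\lambda D_{1/\lambda}\phi$ and $\|D_{1/\lambda}\phi\|_H\leq C\lambda^{-\Lambda}$. Lemma~\ref{lem:splitting} gives $\|\phi-E\phi\|_H\leq C\lambda^\delta$ for all $\lambda\leq1/2$, so $\phi\in H_{\leq\Lambda}$ and $L\phi=0$. As $L$ maps $H_\sigma$ to $H_{\sigma-\gamma}$, it annihilates each component of $\phi$. These components are fixed by $P_t$, and by Lemma~\ref{lem:towers} they are zero modes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hopf}]
Let $\Sigma_n$ be the set of degrees of non-zero $n$-particle slow modes. Define $\Gamma_0=\{0\}$ and $\Gamma_n=\Sigma_n\cup(\Gamma_{n-2}+\gamma+\mathbb N_0)$. These sets are finite in left half-planes, and their non-zero elements have positive real part. By induction and Taylor's formula for $\mathcal C$, the bounded function $F_n$ has an expansion with degrees in $\Gamma_{n-2}+\mathbb N_0$. Equation~\eqref{eq:hopf} shows that $\Theta_n$ is continuous. Taking $t=1$, splitting the integral at $s=\lambda^\gamma$ and using~\eqref{eq:scaling}, we obtain
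\[
 D_\lambda\Theta_n=A(\lambda)\Theta_n+\int_0^1P_sf(\lambda)\dd s+\gamma\int_\lambda^1A(\lambda/\theta)f(\theta)\frac{\mathrm d\theta}\theta,
\]
where $A(\lambda)=D_\lambda P_1$ and $f(\lambda)=\lambda^\gamma D_\lambda F_n$.

Fix $\Lambda>0$ different from the real parts of all elements of $\Gamma_n$. By a \emph{power sum} we mean a finite sum of terms $\lambda^\sigma(\log\lambda)^jv$ with $\sigma\in\Gamma_n$, $\re\sigma<\Lambda$ and $v$ in a given Banach space. By~\eqref{eq:expansion}, the family $A(\lambda)$ is a power sum plus $O(\lambda^\Lambda)$ on $(0,1]$, as operators from $H$ to continuous functions on the closed unit ball. The same holds for $f(\lambda)$ in the norm $\sup_X|\cdot|\,\e^{-R}$, because the remainders in the expansion of $F_n$ have polynomial growth. This norm controls the norm of $H$. It also controls $P_sf(\lambda)$ on the unit ball, uniformly for $s\leq1$. So the first two terms above are power sums plus $O(\lambda^\Lambda)$.

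The third term is a multiplicative convolution. The convolution of two power sums is a power sum, and that of two remainders is $O(\lambda^\Lambda|\log\lambda|)$. In a mixed term, we take the argument of the remainder as the variable of integration and extend the integral to $(0,1)$. This gives a power sum with an error $O(\lambda^\Lambda)$.

Hence $\Theta_n(\lambda x)$ is a power sum plus $O(\lambda^\Lambda|\log\lambda|)$ as $\lambda\to0$, uniformly for $|x|=1$. Its part with $\sigma=0$ is the constant $\Theta_n(0)$, by continuity. The other parts extend to continuous functions of degree $\sigma$ on $X$. As $\Lambda$ can be taken arbitrarily large, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We keep the conventions of Section~\ref{sec:traces}, and set $s(\sigma)=\dim Q_\pi\cS_\sigma$ and $z(\sigma)=\dim Q_\pi\cZ_\sigma$. By Lemmas~\ref{lem:splitting} and~\ref{lem:towers}, the non-zero eigenvalues of $Q_\pi T_\lambda$, listed with algebraic multiplicity, are the numbers $\lambda^\sigma$, each repeated $s(\sigma)$ times. Lidskii's theorem states that the trace of a trace class operator is the sum of its eigenvalues, and Schur's inequality bounds the sum of their squared moduli by the squared Hilbert--Schmidt norm, see~\cite{Sim}. Therefore
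\[
 \re\tr(Q_\pi T_\lambda)\leq\sum_\sigma s(\sigma)\lambda^{\re\sigma}\leq\|Q_\pi T_{\sqrt\lambda}\|_{\rm HS}^2.
\]
By Lemma~\ref{lem:trace}, the sum is comparable to $(1-\lambda)^{-N}$ as $\lambda\to1$. Theorem~\ref{thm:modes}(b) gives $z(\sigma)=s(\sigma)-s(\sigma-\gamma)$. So, for small $u>0$,
\[
 A(u):=\sum_\sigma z(\sigma)\e^{-u\re\sigma}=(1-\e^{-\gamma u})\sum_\sigma s(\sigma)\e^{-u\re\sigma}\asymp u^{1-N}.
\]
The counting function $\mathcal N(\Lambda)=\sum_{\re\sigma\leq\Lambda}z(\sigma)$ satisfies, for any $b>0$,
\[
 A(b/\Lambda)-\e^{-b/2}A\big(b/(2\Lambda)\big)\leq\mathcal N(\Lambda)\leq\e A(1/\Lambda).
\]
Fixing $b$ large, we conclude that $\mathcal N(\Lambda)\asymp\Lambda^{N-1}$ for large $\Lambda$. The upper bound holds in every sector.

Finally, let $n\geq3$. Functions of different degrees are linearly independent, so a reducible zero mode of degree $\sigma$ is a sum of $(n-1)$-particle zero modes of degree $\sigma$. By the upper bound for $n-1$ particles, the reducible modes with $\re\sigma\leq\Lambda$ span a space of dimension $O(\Lambda^{m-d-1})$. For $G=O(d)\times S_n$, the restriction of $\pi$ to $O(d)$ is a multiple of one irreducible representation. Projecting onto its isotypic component, we may take the summands of a reducible mode in the sector $\pi$ from finitely many fixed sectors for $O(d)\times S_{n-1}$. These modes therefore span a space of dimension $O(\Lambda^{N-\min(n-1,d)-1})$. Both dimensions are of lower order than the corresponding counts, which completes the proof.
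\end{proof}

\end{document}
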